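\documentclass[11pt,reqno,oneside]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Proposition}[Thm]{Proposition}
\newtheorem{Corollary}[Thm]{Corollary}
\newtheorem{Definition}[Thm]{Definition}
\newtheorem{Example}[Thm]{Example}
\newtheorem{Remark}[Thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Law}{\operatorname{Law}}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\renewcommand{\d}{{\rm d}}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}
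\allowdisplaybreaks

\title{Uniqueness in law for SPDEs with non-degenerate $\alpha$-stable or Gaussian cylindrical noise: the sharp H\"older threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study stochastic evolution equations in a Hilbert space with multiplicative standard symmetric $\alpha$-stable cylindrical noise for $\alpha\in(1,2]$, where $\alpha=2$ corresponds to cylindrical Brownian motion. The noise coefficient is bounded, uniformly non-degenerate and $\beta$-H\"older continuous, and has no further structure. If the eigenvalues of the linear part grow like $k^\gamma$, we show that the threshold for uniqueness in law is $\beta=\alpha/(2\gamma)$. Above it, uniqueness holds for every bounded measurable drift, together with a Lipschitz estimate in total variation. Below it, there are arbitrarily small perturbations of the identity for which the equation has mutually singular solutions from every initial point. In particular, the Stroock--Varadhan theorem fails in infinite dimensions, and for the heat equation with space-time white noise the threshold is $1/2$. The main tools are second-order estimates for Kolmogorov equations which do not depend on the dimension, and a parametrix built on Kirszbraun's extension theorem.
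\end{abstract}

\begin{flushleft}
\textbf{\textit{AMS 2010 subject classification:}} 60H15, 60G52, 60J35, 35R15
\end{flushleft}

\section{Introduction}

In finite dimensions, non-degenerate noise removes the need for Lipschitz conditions. By the theorem of Stroock and Varadhan \cite{SV}, a diffusion with a bounded, continuous and uniformly elliptic covariance and a bounded measurable drift is unique in law. For equations with non-degenerate stable noise, H\"older continuity of the noise coefficient of any positive order is enough; see e.g.\ Chen et al.\ \cite{CZZ}. It is an old question how much of this theory survives for stochastic partial differential equations (SPDEs).

For Gaussian noise there are several partial answers. Zambotti \cite{Z} treats H\"older perturbations of the covariance which are of trace class, and Athreya et al.\ \cite{ABGP} impose conditions on the entries of the covariance in an eigenbasis of the linear part. For the heat equation on an interval, Bass and Perkins \cite{BP12} reach H\"older exponents above $1/2$, provided that the coefficient is spatially regular and depends on the solution through a weak norm. Without such structure, the best result known to us is due to Han \cite{H1}. It is based on the generalised couplings of Kulik and Scheutzow \cite{KS} and needs an exponent above $3/4$. For coefficients which act pointwise, Han has recently lowered this to $2/3$ in \cite{H2}, and to every positive exponent in \cite{H3}.

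For multiplicative cylindrical stable noise even the Lipschitz theory is recent. Existence of solutions was shown by Kosmala and Riedle \cite{KR} and by Bod\'o, Riedle and T\'ybl \cite{BRT}. Existence and uniqueness under Lipschitz conditions were obtained by Bod\'o et al.\ \cite{BCJR}. We know of no counterpart of the Stroock--Varadhan theory for this noise.

This work is concerned with the equation
\begin{equation}\label{eq:intro}
 \d X(t)=\big(AX(t)+F(X(t))\big)\,\d t+G(X(t))\,\d L(t)
\end{equation}
in a separable Hilbert space $H$. Here $L$ is a standard symmetric $\alpha$-stable cylindrical L\'evy process with $\alpha\in(1,2]$, and $-A$ is self-adjoint with positive eigenvalues $\lambda_k$. The drift $F\colon H\to H$ is bounded and measurable. The coefficient $G\colon H\to\cL(H)$ is bounded and $\beta$-H\"older continuous, and $GG^*$ is bounded away from zero. Suppose for this introduction that $\lambda_k\asymp k^\gamma$ with $\gamma>\alpha/2$. This restriction on $\gamma$ is needed already for the additive equation to have a solution in $H$; see Riedle \cite{RI}. Our two main results show that uniqueness in law is governed by the exponent
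\[
 \beta_c=\frac{\alpha}{2\gamma}.
\]
If $\beta>\beta_c$, uniqueness in law holds for all such $F$ and $G$, and the law at a positive time is a Lipschitz function of the initial point in total variation. If $\beta<\beta_c$, there is a diagonal coefficient $G$, arbitrarily close to the identity in the $\beta$-H\"older norm, for which \eqref{eq:intro} with $F=0$ has two mutually singular solutions from every initial point. We do not decide the case $\beta=\beta_c$.

For the Laplacian on a bounded domain in $\R^d$ one has $\beta_c=\alpha d/4$. In the Gaussian case with $d=1$ we thus replace the exponent $3/4$ of \cite{H1} by the optimal exponent $1/2$, and we see that the result of \cite{H3} cannot be extended from pointwise to general coefficients. To the best of our knowledge, our examples are the first which show that uniform non-degeneracy and H\"older continuity do not imply uniqueness in law for \eqref{eq:intro}, both for Gaussian and for stable noise.

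The obstacle to uniqueness proofs is a mismatch of scales. In time $r$ the noise smooths on the scale $r^{1/\alpha}$ in each direction. But about $r^{-1/\gamma}$ directions are active, so the solution travels the much larger distance $r^{1/\alpha-1/(2\gamma)}$, and freezing the coefficient produces too large an error. We therefore compare \eqref{eq:intro} with another non-linear equation, whose coefficient at time $r$ before the terminal time is a Lipschitz approximation of $G$ on the scale $r^{1/\alpha}$. Such an approximation is provided, in any dimension, by Kirszbraun's theorem. Smoothing a coefficient on a time-dependent scale is familiar from parametrix constructions with rough drifts, see Kulik \cite{K}, and we close the argument by a contraction estimate for the difference of two laws, in the spirit of Bass and Perkins \cite{BP09}.

This comparison requires second-order estimates for the Kolmogorov equation which depend neither on the dimension nor on second derivatives of the coefficient. We obtain them by applying a vector-valued gradient estimate to the differentiated equation. The gradient estimate rests on Bernstein's method, which was developed for non-local operators by Cabr\'e et al.\ \cite{CDV}.

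The counterexample uses the large number of active directions. If the noise intensities in two groups of $n$ modes differ by much more than $n^{-1/2}$, then the sign of the difference can be read off from the state. We let each block of modes copy this sign from the next higher block. The sign then enters the system from infinite frequency, and it is not determined by the initial point. This is reminiscent of Tsirelson's equation \cite{T}, in which information enters from the distant past. Reading and copying the sign is compatible with $\beta$-H\"older continuity when $\beta<\beta_c$.

The paper is organised as follows. Section 2 recalls the noise, its stochastic calculus and the notion of solution. The estimates for Kolmogorov equations are derived in Section 3. Uniqueness is proved in Section 4, where the main result is Theorem \ref{thm:unique}. The counterexample is Theorem \ref{thm:counter} in Section 5, and the two results are combined in Corollary \ref{co:sharp}. The Appendix contains a compactness lemma.

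\section{Preliminaries}

\subsection{The linear part and the noise}

Let $H$ be a real separable Hilbert space and fix $\alpha\in(1,2]$. We write $|\cdot|$ for the norm of $H$ and of Euclidean spaces; tensors carry the Hilbert--Schmidt norm. The operator norm is denoted by $\norm{\cdot}$, the supremum norm by $\norm{\cdot}_\infty$, and the Hilbert--Schmidt operators by $\cL_2(H)$. Positive constants $c,C$ may change from line to line. Throughout the paper we assume:
\begin{itemize}
\item[(A1)] The operator $\Lambda:=-A$ is self-adjoint, and $\Lambda e_k=\lambda_ke_k$ for an orthonormal basis $(e_k)_{k\in\N}$ and numbers $0<\lambda_1\le\lambda_2\le\dots$. For some fixed $\sigma\in(0,1/\alpha)$ we have $\sum_k\lambda_k^{-2\sigma}<\infty$.
\end{itemize}
Let $\Pi_n$ be the orthogonal projection onto $H_n:=\operatorname{span}\{e_1,\dots,e_n\}$. We shall use that $\norm{\Lambda^\sigma e^{-t\Lambda}}\le t^{-\sigma}$ for $t>0$. Denote by $\cH_\sigma$ the Hilbert space of sequences $(b_k)$ in $H$ with $\sum_k\lambda_k^{-2\sigma}|b_k|^2<\infty$. Identifying $B\in\cL(H)$ with $(B^*e_k)_{k\in\N}$, we have $\cL(H)\subseteq\cH_\sigma$ and
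\[
 \norm{B}_\sigma:=\norm{B}_{\cH_\sigma}=\norm{\Lambda^{-\sigma}B}_{\cL_2(H)}\le C\norm{B}.
\]

A standard symmetric $\alpha$-stable cylindrical L\'evy process is a cylindrical $(\mathcal F_t)$-L\'evy process $L$ in $H$ with $\E[\exp(iL(t)h)]=\exp(-t|h|^\alpha)$ for $h\in H$. It can be realised as
\begin{equation}\label{eq:subord}
 L(t)h=\sum_{k=1}^\infty\langle h,e_k\rangle W_k(S(t)),
\end{equation}
where the $W_k$ are independent Brownian motions and $S$ is an independent subordinator with $\E[\exp(-aS(t))]=\exp(-t(2a)^{\alpha/2})$. For $\alpha=2$ we have $S(t)=2t$. For $\alpha<2$ the L\'evy measure of $S$ is of the form $\nu(\d s)=c_\alpha s^{-1-\alpha/2}\,\d s$.

\subsection{Stochastic integration and It\^o's formula}

Integrals with respect to $L$ are those of Bod\'o and Riedle \cite{BR} if $\alpha<2$, and It\^o integrals if $\alpha=2$. For predictable $\cL_2(H)$-valued $\Phi$ we have
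\begin{equation}\label{eq:moment}
 \E\left|\int_0^t\Phi\,\d L\right|\le C\left(\E\int_0^t\norm{\Phi(s)}_{\cL_2(H)}^\alpha\,\d s\right)^{1/\alpha};
\end{equation}
see \cite[Co.\ 3]{KR} for $\alpha<2$.

Let $\xi$ be an isonormal Gaussian process on $H$ and fix $n\in\N$. For $B=(b_k)\in\cH_\sigma$ put $Z_B:=\sum_{k\le n}\xi(b_k)e_k$. This Gaussian vector is linear in $B$ and satisfies $\E|\Lambda^{-\sigma}Z_B|^2\le\norm{B}_\sigma^2$. If $B\in\cL(H)$, its covariance is $\Pi_nBB^*\Pi_n$. For $\phi\in C_b^2(H_n)$ and $\alpha<2$ we define
\begin{align*}
 \cJ_B\phi(x)&:=\int_0^1\E\big[\phi(x+\sqrt s\,Z_B)-\phi(x)\big]\,\nu(\d s),\\
 \cR_B\phi(x)&:=\int_1^\infty\E\big[\phi(x+\sqrt s\,Z_B)-\phi(x)\big]\,\nu(\d s).
\end{align*}
For $\alpha=2$ we put $\cJ_B\phi:=\sum_{i,k\le n}\langle b_i,b_k\rangle\partial_i\partial_k\phi$ and $\cR_B:=0$. In both cases $|\cR_B\phi|\le C\norm{\phi}_\infty$. For $B\in\cL(H)$, the operator $\cJ_B+\cR_B$ is the generator of the L\'evy process $\Pi_nBL$, and both summands depend on $B$ only through $BB^*$.

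We use It\^o's formula in the following form; see \cite[Th.\ 3.5 and Th.\ 5.1]{BRT} for $\alpha<2$. If $\d Y=a(t)\,\d t+\Pi_nB(t)\,\d L$ in $H_n$, with $a$ and $B$ predictable, $a$ locally integrable and $B$ bounded, then
\begin{equation}\label{eq:ito}
 \phi(Y(t))-\int_0^t\Big(\langle a(s),D\phi\rangle+\cJ_{B(s)}\phi+\cR_{B(s)}\phi\Big)(Y(s))\,\d s
\end{equation}
is a local martingale. If $\phi$ also depends on time, its time derivative is added to the integrand.

\subsection{Weak solutions}

Let $F\colon H\to H$ be bounded and Borel, and let $G\colon H\to\cL(H)$ be bounded and such that $x\mapsto G(x)^*e_k$ is continuous for each $k$.

\begin{Definition}
A weak solution of \eqref{eq:intro} consists of a filtered probability space, a process $L$ as above, and a predictable $H$-valued process $X$ such that, for each $t\ge0$, almost surely
\[
 X(t)=e^{-t\Lambda}X(0)+\int_0^te^{-(t-s)\Lambda}F(X(s))\,\d s+\int_0^te^{-(t-s)\Lambda}G(X(s))\,\d L(s).
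\]
Uniqueness in law holds if all weak solutions with the same initial law have the same finite-dimensional distributions.
\end{Definition}

The stochastic integral exists because $\norm{e^{-t\Lambda}G(x)}_{\cL_2(H)}\le Ct^{-\sigma}$ and $\alpha\sigma<1$. For each $n$, the process $\Pi_nX$ has a c\`adl\`ag modification which satisfies
\begin{equation}\label{eq:coord}
 \d\Pi_nX=\big(-\Lambda\Pi_nX+\Pi_nF(X)\big)\,\d t+\Pi_nG(X)\,\d L.
\end{equation}

\section{Dimension-free estimates for Lipschitz coefficients}

Fix $0<c_0\le c_1$ and define
\[
 \cC:=\{B\in\cL(H):\,B=B^*,\ c_0I\le B\le c_1I\}.
\]
This is a bounded convex subset of $\cH_\sigma$. It is closed, since a sequence in $\cC$ which converges in $\cH_\sigma$ converges in the weak operator topology. In this section, constants depend only on $\alpha,\sigma,c_0,c_1$, and in particular not on $n$.

We consider functions $\phi\in C_b^\infty(H_n;E)$ with values in an arbitrary finite-dimensional Euclidean space $E$. The operator $\cJ_B$ acts componentwise. The derivative $D\phi$ takes values in $H_n\otimes E$, and $\Lambda$ acts on the first factor. Writing $\Var Y:=\E|Y-\E Y|^2$, we put
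\[
 \varrho(\phi;x,B):=\begin{cases}\displaystyle\int_0^1\sqrt s\,\big(\Var\phi(x+\sqrt s\,Z_B)\big)^{1/2}\,\nu(\d s),&\alpha<2,\\[2mm] |D\phi(x)|,&\alpha=2,\end{cases}
\]
and $[\phi]:=\sup\{\varrho(\phi;x,B):\,x\in H_n,\ B\in\cC\}$. This is a seminorm, and $[R\phi]\le\norm{R}[\phi]$ for linear maps $R$ on $E$. For $B\in\cC$, the carr\'e du champ $\Gamma_B(\phi):=\cJ_B|\phi|^2-2\langle\phi,\cJ_B\phi\rangle$ equals
\[
 \Gamma_B(\phi)(x)=\int_0^1\E|\phi(x+\sqrt s\,Z_B)-\phi(x)|^2\,\nu(\d s)\quad\text{if }\alpha<2,
\]
and $\Gamma_B(\phi)=2|BD\phi|^2$ if $\alpha=2$.

\begin{Lemma}\label{le:basic}
Let $\phi\in C_b^\infty(H_n;E)$.
\begin{itemize}
\item[{\rm (a)}] We have $[\phi]\le C\norm{\phi}_\infty^{2-\alpha}\norm{D\phi}_\infty^{\alpha-1}$.
\item[{\rm (b)}] If $E=\R$ and $B,B'\in\cC$, then $|\cJ_B\phi-\cJ_{B'}\phi|\le C\norm{B-B'}_\sigma[\Lambda^\sigma D\phi]$.
\item[{\rm (c)}] Let $B\colon H_n\to\cC$ be smooth with Lipschitz constant $\ell$ as a map into $\cH_\sigma$, and let $b(x)$ be the derivative of $y\mapsto\cJ_{B(y)}\phi(x)$ at $y=x$. Then
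\[
 |b(x)|\le C\ell\,[\Lambda^\sigma D\phi]\qquad\text{and}\qquad|b(x)|^2\le C\ell^2\lambda_n^{2\sigma}\,\Gamma_{B(x)}(D\phi)(x).
\]
\item[{\rm (d)}] For $B\in\cC$ and $\tau\in(0,1]$ we have $\frac12\Gamma_B(D\phi)+\tau^{-2/\alpha}\Gamma_B(\phi)\ge c\,\tau^{-1}|D\phi|^2$.
\end{itemize}
\end{Lemma}

\begin{proof}
(a) There is nothing to prove for $\alpha=2$. For $\alpha<2$, the Gaussian Poincar\'e inequality, summed over the components, gives
\[
 \Var\phi(x+\sqrt s\,Z_B)\le\min\big\{\norm{\phi}_\infty^2,\ c_1^2s\norm{D\phi}_\infty^2\big\}.
\]
We split the integral at $s=\norm{\phi}_\infty^2/\norm{D\phi}_\infty^2$ and use $1<\alpha<2$.

(b) and (c) Let $\phi$ be real-valued first. For $\alpha<2$, the derivative of $B\mapsto\cJ_B\phi(x)$ at $B\in\cC$ in the direction $B'=(b_k')\in\cH_\sigma$ is
\[
 \int_0^1\sqrt s\;\E\big\langle\Lambda^\sigma D\phi(x+\sqrt s\,Z_B),\,\Lambda^{-\sigma}Z_{B'}\big\rangle\,\nu(\d s).
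\]
As $Z_{B'}$ is centred, we may centre the first factor. For $\alpha=2$ the derivative is $2\sum_{i\le n}\langle b_i',B\,\partial_iD\phi(x)\rangle$. In both cases the Cauchy--Schwarz inequality bounds its modulus by
\[
 C\norm{B'}_\sigma\,\varrho(\Lambda^\sigma D\phi;x,B).
\]
Since $\cC$ is convex, this proves (b). It also shows for each component of a vector-valued $\phi$ that $|b_i(x)|\le C\ell\varrho(\Lambda^\sigma D\phi_i;x,B(x))$. By Minkowski's inequality we obtain
\[
 |b(x)|\le C\ell\,\varrho(\Lambda^\sigma D\phi;x,B(x)).
\]
This implies the first claim in (c). The second follows because $\varrho(\psi;x,B)^2\le C\Gamma_B(\psi)(x)$ for every $\psi$; for $\alpha<2$ this is the Cauchy--Schwarz inequality together with $\int_0^1s\,\nu(\d s)<\infty$.

(d) For $\alpha=2$ we have $\Gamma_B(\phi)\ge2c_0^2|D\phi|^2$. Let $\alpha<2$ and put $m(s):=\E[D\phi(x+\sqrt s\,Z_B)]$. Gaussian integration by parts gives
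\[
 \E\big[\phi_i(x+\sqrt s\,Z_B)\,\xi(e_k)\big]=\sqrt s\,\langle Bm_i(s),e_k\rangle\qquad\text{for all }k\in\N,
\]
so that $\Var\phi(x+\sqrt s\,Z_B)\ge c_0^2s|m(s)|^2$ by Bessel's inequality. Together with Jensen's inequality, this shows that the left-hand side in (d) is at least
\[
 \int_{\tau^{2/\alpha}/2}^{\tau^{2/\alpha}}\Big(\tfrac12|m(s)-D\phi(x)|^2+\tfrac12c_0^2|m(s)|^2\Big)\,\nu(\d s).
\]
The integrand is at least $c|D\phi(x)|^2$, and the interval has $\nu$-measure $c/\tau$.
\end{proof}

We call $B\colon[0,T]\times H_n\to\cC$ \emph{admissible with constant $\ell$} if it is piecewise constant in time with finitely many pieces, and if each $B(t,\cdot)$, as a map into $\cH_\sigma$, has bounded derivatives of all orders and Lipschitz constant at most $\ell$. For such $B$ we put
\[
 \cA_t\phi(x):=-\langle\Lambda x,D\phi(x)\rangle+\cJ_{B(t,x)}\phi(x).
\]
This is the generator of an equation in $H_n$ with linear drift, with the smooth matrix coefficient $(\Pi_nB^2\Pi_n)^{1/2}$, and with an $n$-dimensional L\'evy noise having moments of all orders. By the standard theory of stochastic flows, see e.g.\ \cite{KU}, there are Markov operators $U_{t,s}$ for $s\le t$, with $U_{t,s}=U_{t,r}U_{r,s}$, which preserve $C_b^\infty(H_n)$ and for which $v_t=U_{t,s}f$ solves $\partial_tv=\cA_tv$, $v_s=f$. All spatial derivatives of $v_t$ are bounded uniformly in $t$, by constants which may depend on $n$, $B$ and $f$. We set
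\[
 \kappa:=\frac1\alpha-\sigma>0.
\]

\begin{Proposition}\label{pr:key}
There are $\epsilon_0,C>0$ with the following property. If $T\le1$ and $B$ is admissible with a constant $\ell$ satisfying $\ell T^\kappa\le\epsilon_0$, then for all $f\in C_b^\infty(H_n)$ we have
\[
 \norm{DU_{T,0}f}_\infty\le CT^{-1/\alpha}\norm{f}_\infty,\qquad[\Lambda^\sigma DU_{T,0}f]\le CT^{-1-\sigma}\norm{f}_\infty.
\]
\end{Proposition}

\begin{proof}
For $T'\le T$, let $M(T')\in[0,\infty]$ be the smallest constant such that
\[
 \norm{DU_{t,s}f}_\infty\le M(T')(t-s)^{-1/\alpha}\norm{f}_\infty
\]
whenever $0<t-s\le T'$, for all Euclidean spaces $E$ and all $f\in C_b^\infty(H_n;E)$. Since $U_{t,s}$ factorises at the midpoint and is a contraction, we have
\begin{equation}\label{eq:double}
 M(T')\le2M(T'/2).
\end{equation}
In Steps 1 and 2 we consider an arbitrary time window and translate its starting point to $0$. Let $\norm{f}_\infty\le1$, $v_t:=U_{t,0}f$ and $w_t:=Dv_t$. Differentiating the equation for $v$ gives
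\begin{equation}\label{eq:w}
 \partial_tw=\cA_tw-\Lambda w+b,
\end{equation}
where $b_t$ is the function from Lemma \ref{le:basic}(c) for $\phi=v_t$.

\textit{Step 1:} We derive a Bernstein inequality. Writing $\Gamma$ for $\Gamma_{B(t,x)}$ and using $\Lambda\ge0$, we have
\[
 (\partial_t-\cA_t)|v|^2=-\Gamma(v),\qquad(\partial_t-\cA_t)|w|^2\le-\Gamma(w)+2|w||b|.
\]
Choose $\theta\in(0,1]$ such that $c/\theta\ge1+2/\alpha$, with $c$ from Lemma \ref{le:basic}(d). Put $C_*:=\theta^{-2/\alpha}$ and $\Phi:=t^{2/\alpha}|w|^2+C_*|v|^2$. Applying Lemma \ref{le:basic}(d) with $\tau=\theta t$ yields
\begin{equation}\label{eq:bern}
 (\partial_t-\cA_t)\Phi\le t^{2/\alpha}\Big(-\tfrac12\Gamma(w)-t^{-1}|w|^2+2|w||b|\Big)\le t^{2/\alpha}\Big(t|b|^2-\tfrac12\Gamma(w)\Big).
\end{equation}
By the second estimate in Lemma \ref{le:basic}(c), the right-hand side is non-positive for $t\le t_0$, where $t_0>0$ depends on $\ell$ and $\lambda_n$ but not on $f$ or $E$. As the operators $U_{t,s}$ are Markov, Duhamel's formula gives $\Phi\le C_*$ for these $t$. Hence
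\begin{equation}\label{eq:start}
 M(T')\le M_*:=2\sqrt{C_*}\qquad\text{for }T'\le t_0\wedge T.
\end{equation}

\textit{Step 2:} We show that, for sufficiently small $\epsilon_0$, the bound $M(T')\le2M_*$ implies
\begin{equation}\label{eq:improve}
 N:=\sup_{t\le T'}t^{1+\sigma}[\Lambda^\sigma w_t]\le C\qquad\text{and}\qquad M(T')\le M_*.
\end{equation}
The number $N$ is finite because $f$ is smooth. Lemma \ref{le:basic}(a) and the assumed bound show, for every $g\in C_b^\infty(H_n;H_n\otimes E)$ and $0<t-s\le T'$, that
\[
 \big[\Lambda^\sigma e^{-(t-s)\Lambda}U_{t,s}g\big]\le C(t-s)^{-\sigma}(t-s)^{-(\alpha-1)/\alpha}\norm{g}_\infty=C(t-s)^{\kappa-1}\norm{g}_\infty.
\]
This is the place where the gradient estimate is needed for vector-valued functions. From \eqref{eq:w} we obtain
\[
 w_t=e^{-t\Lambda/2}U_{t,t/2}w_{t/2}+\int_{t/2}^te^{-(t-s)\Lambda}U_{t,s}b_s\,\d s.
\]
Here $\norm{w_{t/2}}_\infty\le Ct^{-1/\alpha}$ by assumption, and $\norm{b_s}_\infty\le C\ell Ns^{-1-\sigma}$ by Lemma \ref{le:basic}(c). Consequently,
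\[
 [\Lambda^\sigma w_t]\le Ct^{-1-\sigma}+C\ell N\int_{t/2}^t(t-s)^{\kappa-1}s^{-1-\sigma}\,\d s\le Ct^{-1-\sigma}(1+\epsilon_0N).
\]
For small $\epsilon_0$ this gives $N\le C$. Inserting $\norm{b_s}_\infty\le C\ell s^{-1-\sigma}$ into \eqref{eq:bern}, we conclude that
\[
 t^{2/\alpha}\norm{w_t}_\infty^2\le C_*+C\ell^2\int_0^ts^{2\kappa-1}\,\d s\le C_*+C\epsilon_0^2.
\]
After decreasing $\epsilon_0$ once more, the right-hand side is at most $M_*^2$. This proves \eqref{eq:improve}.

\textit{Step 3:} By \eqref{eq:start} we have $M(2^{-i}T)\le M_*$ for large $i$. By \eqref{eq:double} and Step 2, this bound passes from $i$ to $i-1$. Thus \eqref{eq:improve} holds for $T'=T$, which completes the proof.
\end{proof}

\section{Uniqueness in law}

In addition to (A1), we impose the following conditions:
\begin{itemize}
\item[(A2)] The mapping $F\colon H\to H$ is bounded and Borel measurable.
\item[(A3)] The mappings $x\mapsto G(x)^*e_k$ are continuous, and $\hat G:=(GG^*)^{1/2}$ takes values in $\cC$ for some $0<c_0\le c_1$. There are $K<\infty$ and $\beta\in(\alpha\sigma,1]$ such that
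\[
 \|\hat G(x)-\hat G(y)\|_\sigma\le K|x-y|^\beta\qquad\text{for all }x,y\in H.
\]
\end{itemize}

\begin{Remark}\label{re:op}
Condition (A3) holds if $G\colon H\to\cL(H)$ is bounded, $GG^*\ge c_0^2I$, and $G$ is $\beta$-H\"older continuous in the operator norm for some $\beta\in(\alpha\sigma,1]$. Indeed, self-adjoint operators $P,Q\ge c_0^2I$ satisfy $\|P^{1/2}-Q^{1/2}\|\le(2c_0)^{-1}\norm{P-Q}$.
\end{Remark}

We write $\norm{\mu}_{\rm TV}$ for the supremum of $\int f\,\d\mu$ over all Borel functions $f$ with $|f|\le1$.

\begin{Thm}\label{thm:unique}
Assume {\rm (A1)--(A3)}.
\begin{itemize}
\item[{\rm (a)}] Uniqueness in law holds for \eqref{eq:intro}.
\item[{\rm (b)}] For each $T>0$ there is $C_T<\infty$ such that all weak solutions $X$ and $X'$, starting from points $x$ and $x'$ in $H$, satisfy
\[
 \norm{\Law X(t)-\Law X'(t)}_{\rm TV}\le C_T\,t^{-1/\alpha}|x-x'|\qquad\text{for all }t\in(0,T].
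\]
\item[{\rm (c)}] If $F$ is continuous, then a weak solution exists from every $x\in H$.
\end{itemize}
\end{Thm}

Before turning to the proof we give an application, which shows why (A3) is formulated in the norm $\norm{\cdot}_\sigma$.

\begin{Example}
Let $A$ be the Dirichlet Laplacian on a smooth bounded domain $\mathcal O\subseteq\R^d$ with $\alpha d<4$, and let $H=L^2(\mathcal O)$. Consider
\[
 \partial_tu=\Delta u+f(u)+g(u)\dot L,
\]
where $f\colon\R\to\R$ is bounded and measurable, and $g\colon\R\to[c_0,c_1]$ is $\beta$-H\"older continuous with $\alpha d/4<\beta\le1$. Choose $\sigma\in(d/4,\beta/\alpha)$. The on-diagonal heat kernel bound gives $\sup_y\sum_k\lambda_k^{-2\sigma}e_k(y)^2<\infty$. Hence (A1) holds, and the multiplication operators $G(u)$ by $g(u)$ satisfy
\[
 \norm{G(u)-G(v)}_\sigma\le C|g(u)-g(v)|\le C|u-v|^\beta.
\]
Theorem \ref{thm:unique} therefore gives uniqueness in law. For $\alpha=2$ and $d=1$, such pointwise coefficients are treated on the torus for all $\beta>0$ in \cite{H3}.
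\end{Example}

The approximation in the next lemma is a standard consequence of Kirszbraun's theorem; see \cite[Ch.\ 1 and 2]{BL}. The theorem states that a Lipschitz map from a subset of a Hilbert space into a Hilbert space extends to the whole space with the same Lipschitz constant.

\begin{Lemma}\label{le:kirsz}
For all $n\in\N$ and $\delta>0$ there is a map $B^\delta\colon H_n\to\cC$ which is admissible with constant $K\delta^{\beta-1}$ and satisfies $\|\hat G(x)-B^\delta(x)\|_\sigma\le3K\delta^\beta$ for all $x\in H_n$.
\end{Lemma}

\begin{proof}
On a maximal $\delta$-separated subset of $H_n$, the map $\hat G$ has Lipschitz constant at most $K\delta^{\beta-1}$ as a map into $\cH_\sigma$. We extend this restriction to $H_n$ by Kirszbraun's theorem and compose it with the metric projection of $\cH_\sigma$ onto $\cC$. The result has the same Lipschitz bound and agrees with $\hat G$ on a $\delta$-net, so it differs from $\hat G$ by at most $2K\delta^\beta$. Finally, we convolve with a smooth probability density supported in the ball of radius $\delta$ in $H_n$. This preserves the Lipschitz bound and the closed convex set $\cC$, and adds at most $K\delta^\beta$ to the error.
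\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:unique}]
Let $X$ and $X'$ be weak solutions. Denote their laws at time $t$ by $\mu_t$ and $\mu_t'$, and put $\Delta(t):=\norm{\mu_t-\mu_t'}_{\rm TV}$. This norm can be computed with a countable family of functions $f\circ\Pi_m$, where $m\in\N$, $f\in C_b^\infty(H_m)$ and $|f|\le1$. In particular, $\Delta$ is measurable. Functions on $H_n$ are regarded as functions on $H$ by composition with $\Pi_n$. Define
\[
 \vartheta:=\min\{\beta/\alpha-\sigma,\ 1-1/\alpha\}>0,
\]
and choose $T_0\le1$ such that $KT_0^{\beta/\alpha-\sigma}\le\epsilon_0$, with $\epsilon_0$ from Proposition \ref{pr:key}.

\textit{Step 1:} We construct the parametrix. Fix $t\le T_0$ and $f\in C_b^\infty(H_m)$ with $|f|\le1$. Let $n\ge m$ and let $J\in\N$ satisfy $2^{-J}<t$. With the maps from Lemma \ref{le:kirsz} and $\delta_j:=2^{-j/\alpha}$, define a coefficient on $H_n$ by
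\[
 B(r,\cdot):=\begin{cases}c_1I,&0\le r\le2^{-J},\\ B^{\delta_j},&2^{-j-1}<r\le2^{-j},\ \ 0\le j<J.\end{cases}
\]
Let $v_r:=U_{r,0}f$ for $r\in[0,t]$, so that $|v_r|\le1$. On the time interval $[r/2,r]$, the coefficient is admissible with constant $\ell=K(r/2)^{(\beta-1)/\alpha}$, and
\[
 \ell\,(r/2)^\kappa=K(r/2)^{\beta/\alpha-\sigma}\le\epsilon_0.
\]
Proposition \ref{pr:key}, applied on this interval with the initial function $v_{r/2}$, gives
\begin{equation}\label{eq:vr}
 \norm{Dv_r}_\infty\le Cr^{-1/\alpha},\qquad[\Lambda^\sigma Dv_r]\le Cr^{-1-\sigma},
\end{equation}
with $C$ independent of $f$, $n$ and $J$.

\textit{Step 2:} We derive a Volterra inequality for $\Delta$. Apply It\^o's formula \eqref{eq:ito} to $v_{t-s}(\Pi_nX(s))$ and use \eqref{eq:coord}. The terms containing $\Lambda$ cancel, and we obtain
\begin{equation}\label{eq:duhamel}
 \int f\,\d\mu_t=\int v_t\,\d\mu_0+\int_0^t\!\int g_r\,\d\mu_{t-r}\,\d r,
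\end{equation}
where
\[
 g_r(x):=\Big(\langle F(x),Dv_r\rangle+\cR_{\hat G(x)}v_r+\big(\cJ_{\hat G(x)}-\cJ_{B(r,\Pi_nx)}\big)v_r\Big)(\Pi_nx).
\]
The local martingale in \eqref{eq:ito} is a martingale here, since $v$ and $g$ are bounded for fixed $n$ and $J$. Equation \eqref{eq:duhamel} holds for $\mu'$ with the same functions $v_t$ and $g_r$.

For $r\le2^{-J}$ the coefficient is constant and diagonal. Hence $v_r$ depends only on $\Pi_mx$, and its derivatives are bounded by those of $f$. It follows that $|g_r|\le C_f$ for these $r$, with $C_f$ independent of $n$ and $J$.

For $r>2^{-J}$, put $q_n(x):=1\wedge|x-\Pi_nx|^\beta$. Condition (A3), boundedness of $\cC$ and Lemma \ref{le:kirsz} give
\[
 \|\hat G(x)-B(r,\Pi_nx)\|_\sigma\le Cr^{\beta/\alpha}+Cq_n(x).
\]
From Lemma \ref{le:basic}(b) and \eqref{eq:vr} we deduce that
\[
 |g_r(x)|\le Cr^{\vartheta-1}+Cr^{-1-\sigma}q_n(x).
\]
By truncating $g_r$ at the level $Cr^{\vartheta-1}$, we see that
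\[
 \left|\int g_r\,\d(\mu_{t-r}-\mu_{t-r}')\right|\le Cr^{\vartheta-1}\Delta(t-r)+C2^{J(1+\sigma)}\int q_n\,\d(\mu_{t-r}+\mu_{t-r}').
\]
We subtract the two versions of \eqref{eq:duhamel} and let first $n\to\infty$ and then $J\to\infty$. The terms containing $q_n$ vanish by dominated convergence, and the contribution of $r\le2^{-J}$ vanishes afterwards. Taking the supremum over $f$ results in
\begin{equation}\label{eq:volterra}
 \Delta(t)\le a(t)+C\int_0^t(t-s)^{\vartheta-1}\Delta(s)\,\d s\qquad\text{for }t\le T_0.
\end{equation}
Here we may take $a(t)=\Delta(0)$, because $|v_t|\le1$. If the solutions start from points $x$ and $x'$, we may also take $a(t)=Ct^{-1/\alpha}|x-x'|$, by \eqref{eq:vr}.

\textit{Step 3:} We prove (a) and (b). The function $\Delta$ is bounded, and
\[
 \int_0^t(t-s)^{\vartheta-1}\,\d s=Ct^\vartheta,\qquad\int_0^t(t-s)^{\vartheta-1}s^{-1/\alpha}\,\d s=Ct^{\vartheta-1/\alpha}.
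\]
After decreasing $T_0$, independently of the solutions, the integral in \eqref{eq:volterra} can therefore be absorbed. The two choices of $a$ give
\[
 \sup_{t\le T_0}\Delta(t)\le2\Delta(0)\qquad\text{and}\qquad\sup_{t\le T_0}t^{1/\alpha}\Delta(t)\le C|x-x'|,
\]
respectively. A time shift of a weak solution is a weak solution, so the first bound can be iterated. This proves (b), and it shows that the initial law determines $\mu_t$ for all $t$.

The passage to finite-dimensional distributions is the usual one; see \cite[Th.\ 4.4.2]{EK}. Suppose that the laws at the times $t_1<\dots<t_k$ agree. We reweight both probability measures by the same bounded, strictly positive and normalised function of the values at these times. The processes shifted by $t_k$ are then weak solutions with the same initial law. Hence their laws agree at every later time $t_{k+1}$, and (a) follows by induction.

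\textit{Step 4:} We prove (c). Define $X_m$ recursively by \eqref{eq:approx} in the Appendix, with
\[
 F_m(s):=F(X_m(i/m)),\qquad G_m(s):=G(X_m(i/m))\qquad\text{for }s\in(i/m,(i+1)/m].
\]
Lemma \ref{le:compact}(a) and continuity of the coefficients show that the hypothesis of Lemma \ref{le:compact}(b) is satisfied. Thus a weak solution exists.
\end{proof}

\section{Non-uniqueness below the threshold}

In this section we assume that, for some $\gamma>\alpha/2$,
\begin{equation}\label{eq:weyl}
 ck^\gamma\le\lambda_k\le Ck^\gamma\qquad\text{for all }k\in\N.
\end{equation}
Then (A1) holds for every $\sigma\in(1/(2\gamma),1/\alpha)$.

\begin{Thm}\label{thm:counter}
Assume \eqref{eq:weyl}, and let $0<\beta<\alpha/(2\gamma)$ and $\epsilon\in(0,1/2)$. There is a map $G\colon H\to\cL(H)$, diagonal in the basis $(e_k)$, such that
\[
 \norm{G(x)-I}\le\epsilon,\qquad\norm{G(x)-G(y)}\le\epsilon|x-y|^\beta\qquad\text{for all }x,y\in H,
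\]
and with the following property. For every $x\in H$, Equation \eqref{eq:intro} with $F=0$ has two weak solutions starting from $x$ whose laws on $L^1([0,T];H)$ are mutually singular for every $T>0$.
\end{Thm}

Combining this with Theorem \ref{thm:unique} and Remark \ref{re:op} identifies the threshold.

\begin{Corollary}\label{co:sharp}
Assume \eqref{eq:weyl} and let $\beta\in(0,1]$. Consider all bounded Borel drifts $F$ and all bounded, $\beta$-H\"older continuous $G\colon H\to\cL(H)$ for which $GG^*$ is bounded away from zero. If $\beta>\alpha/(2\gamma)$, then uniqueness in law holds for all these coefficients. If $\beta<\alpha/(2\gamma)$, then it fails for some of them.
\end{Corollary}

We now construct the coefficient. Fix $\eta>0$ with $2\eta<1/2-\gamma\beta/\alpha$, and put
\[
 h_j:=2^{\eta j},\qquad\mu_j:=2^{\gamma j},\qquad n_j:=\lfloor2^{j-1}/h_j\rfloor,\qquad\epsilon_j:=h_j^2\,2^{-j/2},\qquad d_j:=\mu_j^{-1/\alpha}.
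\]
For large $j$, the interval $[2^j,2^{j+1})$ contains $\lfloor h_j\rfloor$ disjoint runs of $2n_j$ consecutive integers. By \eqref{eq:weyl}, one of these runs, which we call $I_j$, satisfies
\begin{equation}\label{eq:spread}
 |\lambda_k-\lambda_l|\le C\mu_j/h_j\qquad\text{for all }k,l\in I_j.
\end{equation}
Let $I_j^+$ and $I_j^-$ consist of the even and of the odd members of $I_j$, and let $\Pi_j^\pm$ be the corresponding orthogonal projections. With $\psi(z):=(z\wedge1)\vee(-1)$ we define
\[
 \omega_j(x):=\psi\left(\frac{|\Pi_{j+1}^+x|-|\Pi_{j+1}^-x|}{d_{j+1}}\right),\qquad G(x):=I+\sum_{j\ge j_0}\epsilon_j\,\omega_j(x)\,(\Pi_j^+-\Pi_j^-).
\]
As the blocks are orthogonal, we have $\norm{G(x)-I}\le\sup_{j\ge j_0}\epsilon_j$ and
\[
 \norm{G(x)-G(y)}\le\sup_{j\ge j_0}\epsilon_j\min\{2,\ 2|x-y|/d_{j+1}\}\le2\sup_{j\ge j_0}\epsilon_jd_{j+1}^{-\beta}\,|x-y|^\beta.
\]
Since $\epsilon_jd_{j+1}^{-\beta}=C2^{(2\eta-1/2+\gamma\beta/\alpha)j}\to0$, the two bounds in Theorem \ref{thm:counter} hold if $j_0$ is large. We fix such a $j_0$.

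For $J>j_0$, let $G^J$ be obtained from $G$ by replacing $\omega_j$ with the constant $+1$ for all $j\ge J$. Then $\sup_x\|G^J(x)-G(x)\|\to0$ as $J\to\infty$. We realise $L$ by \eqref{eq:subord} and fix $x\in H$. The equation with coefficient $G^J$ and initial point $x$ has an explicit solution $X^J$. Indeed, all modes outside $I_{j_0},\dots,I_{J-1}$ have constant coefficients, and the remaining blocks are obtained one after the other, starting with $I_{J-1}$. For $k\in I_j^\pm$ and $j_0\le j\le J$ we have
\begin{equation}\label{eq:block}
 \langle X^J(t),e_k\rangle=e^{-\lambda_kt}\langle x,e_k\rangle+\int_0^te^{-\lambda_k(t-s)}\big(1\pm\epsilon_j\zeta_j(s)\big)\,\d W_k(S(s)).
\end{equation}
Here $\zeta_J:=1$, and for $j<J$ the process $\zeta_j$ is the left-continuous version of $\omega_j(X^J)$. It depends only on $S$ and on the Brownian motions of higher blocks.

Put $\tau_j:=h_j/\mu_j$ and $T_j:=\sum_{i>j}\tau_i$. Since $\eta<\gamma$, we have $T_j\to0$. Define
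\[
 p_j^J:=\sup_{T_j\le t\le1}P(\zeta_j(t)\ne1),
\]
so that $p_J^J=0$. The next lemma shows that each block passes the sign on to the block below.

\begin{Lemma}\label{le:copy}
There are $j_1\ge j_0$ and $c,C>0$, independent of $J$, such that
\[
 p_{j-1}^J\le Ch_j^3\,p_j^J+C\exp(-c\,h_j^{1/2})\qquad\text{for all }j_1<j\le J.
\]
\end{Lemma}

\begin{proof}
Let $j$ be large and fix $t\in[T_{j-1},1]$, so that $t-\tau_j\ge T_j$. Let $\lambda:=\min_{k\in I_j}\lambda_k$, which is comparable to $\mu_j$, and define
\[
 V:=\int_{t-\tau_j}^te^{-2\lambda(t-s)}\,\d S(s),\qquad V_{\rm bad}:=\int_{t-\tau_j}^t\mathbf 1_{\{\zeta_j(s)\ne1\}}\,\d S(s),\qquad V_{\rm old}:=e^{-2\lambda\tau_j}S(1).
\]

\textit{Step 1:} We show that the event
\[
 \Omega_j:=\big\{V\ge d_j^2/h_j,\quad V_{\rm bad}\le d_j^2/h_j^2,\quad V_{\rm old}\le\epsilon_jd_j^2/h_j^2\big\}
\]
satisfies
\begin{equation}\label{eq:good}
 P(\Omega_j^c)\le Ch_j^3\,p_j^J+C\exp(-c\,h_j^{1/2}).
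\end{equation}
We have $V\ge c\,(S(t)-S(t-1/\mu_j))$, and this increment has the law of $d_j^2S(1)$. The exponential Markov inequality gives
\[
 P(V<d_j^2/h_j)\le P(S(1)<C/h_j)\le e\,\E\big[e^{-h_jS(1)/C}\big]\le C\exp(-c\,h_j^{\alpha/2}).
\]
Next, let $D\subseteq\Omega\times[0,1]$ be predictable, put $Y(s):=\int_0^s\mathbf 1_D\,\d S$ and let $a>0$. The compensation formula, or the chain rule if $\alpha=2$, yields
\[
 \E\big[1-e^{-Y(1)/a}\big]=(2/a)^{\alpha/2}\,\E\int_0^1e^{-Y(s)/a}\mathbf 1_D(s)\,\d s.
\]
It follows that
\begin{equation}\label{eq:tail}
 P(Y(1)>a)\le Ca^{-\alpha/2}\,\E\int_0^1\mathbf 1_D(s)\,\d s.
\end{equation}
Applied to $V_{\rm bad}$, this shows
\[
 P(V_{\rm bad}>d_j^2/h_j^2)\le C\mu_jh_j^\alpha\,\tau_j\,p_j^J\le Ch_j^3\,p_j^J.
\]
Finally, $\lambda\tau_j\ge ch_j$, whereas $\epsilon_jd_j^2/h_j^2$ is a power of $h_j$. Thus \eqref{eq:tail} with $D=\Omega\times[0,1]$ shows that the third condition fails with probability at most $Ce^{-ch_j}$. This proves \eqref{eq:good}.

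\textit{Step 2:} We condition on $S$ and on all $W_k$ with $k\notin I_j$. This determines $\zeta_j$ and $\Omega_j$. The stochastic integrals in \eqref{eq:block} are then independent centred Gaussian variables with variances
\[
 v_k=\int_0^te^{-2\lambda_k(t-s)}\big(1\pm\epsilon_j\zeta_j(s)\big)^2\,\d S(s),\qquad k\in I_j^\pm.
\]
Put $V_k:=\int_{t-\tau_j}^te^{-2\lambda_k(t-s)}\,\d S(s)$. By \eqref{eq:spread} we have $cV\le V_k\le V$. Since $V_k$ is monotone in $k$, and the sets $I_j^\pm$ interlace and have equal size, the sums of $V_k$ over $I_j^+$ and over $I_j^-$ differ by at most $V$. Moreover,
\begin{align*}
 v_k&\ge(1+\epsilon_j)^2V_k-4\epsilon_jV_{\rm bad}&&\text{for }k\in I_j^+,\\
 v_k&\le(1-\epsilon_j)^2V_k+4\epsilon_jV_{\rm bad}+4V_{\rm old}&&\text{for }k\in I_j^-.
\end{align*}
On $\Omega_j$ we have $V_{\rm bad}\le V/h_j$ and $V_{\rm old}\le\epsilon_jV/h_j$, and so $v_k\le CV$ for all $k\in I_j$. Writing $\Sigma_\pm:=\sum_{k\in I_j^\pm}v_k$, we obtain on $\Omega_j$ that
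\[
 \Sigma_+-\Sigma_-\ge\big(c\,\epsilon_jn_j-2-12\,\epsilon_jn_j/h_j\big)V\ge c\,\epsilon_jn_jV
\]
for large $j$, because $\epsilon_jn_j\to\infty$. As $\Sigma_\pm\le Cn_jV$, it follows that
\begin{equation}\label{eq:signal}
 \sqrt{\Sigma_+}-\sqrt{\Sigma_-}\ge c\,\epsilon_j\sqrt{n_jV}\ge c\,h_j^{3/2}\sqrt V.
\end{equation}

\textit{Step 3:} Let $Y^\pm$ be the stochastic part of $\Pi_j^\pm X^J(t)$. On $\Omega_j$, the norm $|Y^\pm|$ is a $C\sqrt V$-Lipschitz function of a standard Gaussian vector. By the Poincar\'e inequality, its mean differs from $\sqrt{\Sigma_\pm}$ by at most $C\sqrt V$. By Gaussian concentration, the two inequalities
\[
 \Big||Y^\pm|-\sqrt{\Sigma_\pm}\Big|\le h_j\sqrt V
\]
hold with conditional probability at least $1-C\exp(-ch_j^2)$. The deterministic part of $\Pi_j^\pm X^J(t)$ has norm at most $e^{-ch_j}|x|$, because $t\ge\tau_j$, and on $\Omega_j$ this is at most $\sqrt V$ for large $j$. When these bounds hold, \eqref{eq:signal} gives
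\[
 |\Pi_j^+X^J(t)|-|\Pi_j^-X^J(t)|\ge c\,h_j^{3/2}\sqrt V\ge c\,h_jd_j\ge d_j
\]
for large $j$, that is, $\omega_{j-1}(X^J(t))=1$. As $\zeta_{j-1}(t)=\omega_{j-1}(X^J(t))$ almost surely, the claim follows from \eqref{eq:good}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:counter}]
We iterate Lemma \ref{le:copy}, starting from $p_J^J=0$. Since $\prod_{l\le i}(Ch_l^3)\le2^{Ci^2}$, we obtain for $j_1\le j<J$ that
\[
 p_j^J\le\bar p_j:=\sum_{i>j}2^{Ci^2}\exp\big(-c\,2^{\eta i/2}\big).
\]
The numbers $\bar p_j$ do not depend on $J$ and are summable. By Lemma \ref{le:compact}, a subsequence of $(X^J)$ converges in law in $L^1_{\rm loc}(\R_+;H)$ to a weak solution $X^+$ of \eqref{eq:intro} with $F=0$ and initial point $x$. As $\omega_j$ is bounded and continuous, it follows that
\[
 \E\int_{T_j}^1\big(1-\omega_j(X^+(t))\big)\,\d t\le2\bar p_j\qquad\text{for all }j\ge j_1.
\]
Summing over $j$ and using $T_j\to0$ shows that, almost surely,
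\[
 \lim_{j\to\infty}\omega_j(X^+(t))=1\qquad\text{for almost every }t\in(0,1).
\]
Now replace the constant $+1$ in the definition of $G^J$ by $-1$. The same argument, with the roles of $I_j^+$ and $I_j^-$ exchanged, produces a weak solution $X^-$ of the same equation for which this limit equals $-1$. Hence the laws of $X^+$ and $X^-$ on $L^1([0,T];H)$ are concentrated on disjoint Borel sets for every $T>0$.
\end{proof}

\section{Appendix}

The following lemma is a version of the usual compactness construction of weak solutions; compare \cite{GG} for the Gaussian case.

\begin{Lemma}\label{le:compact}
Assume {\rm (A1)} and let $x\in H$. Let $F_m$ and $G_m$ be predictable processes with values in $H$ and $\cL(H)$ which are bounded uniformly in $m\in\N$, and put
\begin{equation}\label{eq:approx}
 X_m(t):=e^{-t\Lambda}x+\int_0^te^{-(t-s)\Lambda}F_m(s)\,\d s+\int_0^te^{-(t-s)\Lambda}G_m(s)\,\d L(s).
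\end{equation}
\begin{itemize}
\item[{\rm (a)}] For each $T>0$, the family $\{X_m(t):m\in\N,\ t\le T\}$ is tight in $H$, and the maps $t\mapsto X_m(t)$ are uniformly equicontinuous from $[0,T]$ to $L^1(\Omega;H)$. The sequence $(X_m)$ is tight in $L^1_{\rm loc}(\R_+;H)$.
\item[{\rm (b)}] Let $F$ be bounded and continuous, and let $G$ be bounded with $G(\cdot)^*e_k$ continuous for all $k$. Suppose that $F_m-F(X_m)$ and $(G_m-G(X_m))^*e_k$ tend to zero in measure on $\Omega\times[0,T]$ for all $k$ and $T$. Then every limit law of $(X_m)$ is the law of a weak solution of \eqref{eq:intro} starting from $x$.
\end{itemize}
\end{Lemma}

\begin{proof}
(a) We have $\|(I-\Pi_n)e^{-t\Lambda}\|_{\cL_2(H)}\le t^{-\sigma}\norm{I-\Pi_n}_\sigma$ and $\alpha\sigma<1$. Inequality \eqref{eq:moment} therefore gives
\[
 \sup_{m\in\N,\ t\le T}\E|(I-\Pi_n)X_m(t)|\le|(I-\Pi_n)x|+C\lambda_{n+1}^{-1}+C_T\norm{I-\Pi_n}_\sigma,
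\]
which tends to zero as $n\to\infty$. It also gives $\E|\Pi_n(X_m(t)-X_m(s))|\le C_{n,T}|t-s|^{1/\alpha}$ for $s,t\le T$. Hence $(\Pi_nX_m)_m$ is bounded in $L^1(\Omega;W^{\theta,1}([0,T];H_n))$ for $0<\theta<1/\alpha$, and this Sobolev space embeds compactly in $L^1([0,T];H_n)$. These facts imply all claims in (a).

(b) We regard $L$ as the sequence of its c\`adl\`ag coordinates. Along a subsequence, $(X_m,L)$ converges in law to a pair $(X,\tilde L)$. Independence of the future increments of the noise from the past is preserved in the limit. Thus $\tilde L$ is a standard symmetric $\alpha$-stable cylindrical L\'evy process for the augmented filtration generated by $\tilde L$ and $\int_0^\cdot X\,\d s$, and $X$ has a predictable representative.

Fix $k$ and $T$. By the hypothesis and \eqref{eq:moment}, the $k$-th coordinate of \eqref{eq:coord} holds for $X_m$ up to an error which tends to zero in $L^1(\Omega\times[0,T])$. All its terms except the stochastic integral are continuous functions of $X_m\in L^1([0,T];H)$.

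To treat the stochastic integral, put $g(z):=G(z(\cdot))^*e_k$ for $z\in L^1([0,T];H)$. Let $g^N(z)$ be the step function which vanishes on $[0,1/N]$ and, on $(i/N,(i+1)/N]$, equals the average of $\Pi_Ng(z)$ over the preceding interval. Then $g^N(z)\to g(z)$ in $L^\alpha([0,T];H)$, boundedly and uniformly for $z$ in compact sets. By tightness and \eqref{eq:moment}, replacing $g$ by $g^N$ in the stochastic integral causes an error which tends to zero as $N\to\infty$, uniformly in $m$ and also for the limiting pair. For fixed $N$, the integral of $g^N$ is a finite sum. As an element of $L^1([0,T])$, it is almost surely a continuous function of the pair, since the noise has no fixed times of discontinuity.

It follows that $(X,\tilde L)$ satisfies \eqref{eq:coord} with initial point $x$ for almost all times. Hence $X$ agrees almost everywhere with the right-hand side of the mild equation. That right-hand side has a predictable modification, obtained by taking left limits in each coordinate, and this modification is the required weak solution.
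\end{proof}

\begin{thebibliography}{99}

\bibitem{ABGP} S.~R. Athreya, R.~F. Bass, M.~Gordina and E.~A. Perkins. Infinite dimensional stochastic differential equations of Ornstein--Uhlenbeck type. \emph{Stochastic Process. Appl.} 116:381--406, 2006.

\bibitem{BP09} R.~F. Bass and E.~A. Perkins. A new technique for proving uniqueness for martingale problems. \emph{Ast\'erisque} 327:47--53, 2009.

\bibitem{BP12} R.~F. Bass and E.~A. Perkins. Uniqueness in law for parabolic SPDEs and infinite-dimensional SDEs. \emph{Electron. J. Probab.} 17, 2012.

\bibitem{BL} Y.~Benyamini and J.~Lindenstrauss. \emph{Geometric Nonlinear Functional Analysis, Vol.~1}. American Mathematical Society, 2000.

\bibitem{BCJR} G.~Bod\'o, S.~Cox, A.~Jakubowski and M.~Riedle. Stochastic evolution equations driven by arbitrary cylindrical L\'evy processes. arXiv:2605.13727, 2026.

\bibitem{BR} G.~Bod\'o and M.~Riedle. Stochastic integration with respect to canonical $\alpha$-stable cylindrical L\'evy processes. \emph{Electron. J. Probab.} 27, 2022.

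\bibitem{BRT} G.~Bod\'o, M.~Riedle and O.~T\'ybl. SPDEs driven by standard symmetric $\alpha$-stable cylindrical L\'evy processes: existence, Lyapunov functionals and It\^o formula. arXiv preprint, 2024.

\bibitem{CDV} X.~Cabr\'e, S.~Dipierro and E.~Valdinoci. The Bernstein technique for integro-differential equations. \emph{Arch. Ration. Mech. Anal.} 243:1597--1652, 2022.

\bibitem{CZZ} Z.-Q. Chen, X.~Zhang and G.~Zhao. Supercritical SDEs driven by multiplicative stable-like L\'evy processes. \emph{Trans. Amer. Math. Soc.} 374:7621--7655, 2021.

\bibitem{EK} S.~N. Ethier and T.~G. Kurtz. \emph{Markov Processes: Characterization and Convergence}. Wiley, 1986.

\bibitem{GG} D.~Gatarek and B.~Goldys. On weak solutions of stochastic equations in Hilbert spaces. \emph{Stochastics Stochastics Rep.} 46:41--51, 1994.

\bibitem{H1} Y.~Han. Exponential ergodicity of stochastic heat equations with H\"older coefficients. arXiv preprint, 2022.

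\bibitem{H2} Y.~Han. Stochastic heat equation with nondegenerate H\"older diffusion coefficient: uniqueness below the three-fourth threshold. arXiv:2608.01279, 2026.

\bibitem{H3} Y.~Han. Weak uniqueness for the stochastic heat equation with nondegenerate diffusion: the full H\"older regime. arXiv:2611.07310, 2026.

\bibitem{KR} T.~Kosmala and M.~Riedle. Stochastic evolution equations driven by cylindrical stable noise. \emph{Stochastic Process. Appl.} 149:278--307, 2022.

\bibitem{K} A.~Kulik. On weak uniqueness and distributional properties of a solution to an SDE with $\alpha$-stable noise. \emph{Stochastic Process. Appl.} 129:473--506, 2019.

\bibitem{KS} A.~Kulik and M.~Scheutzow. Well-posedness, stability and sensitivities for stochastic delay equations: a generalized coupling approach. \emph{Ann. Probab.} 48:3041--3076, 2020.

\bibitem{KU} H.~Kunita. \emph{Stochastic Flows and Jump-Diffusions}. Springer, 2019.

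\bibitem{RI} M.~Riedle. Stable cylindrical L\'evy processes and the stochastic Cauchy problem. \emph{Electron. Commun. Probab.} 23, 2018.

\bibitem{SV} D.~W. Stroock and S.~R.~S. Varadhan. \emph{Multidimensional Diffusion Processes}. Springer, 1979.

\bibitem{T} B.~S. Tsirelson. An example of a stochastic differential equation having no strong solution. \emph{Theory Probab. Appl.} 20:416--418, 1975.

\bibitem{Z} L.~Zambotti. An analytic approach to existence and uniqueness for martingale problems in infinite dimensions. \emph{Probab. Theory Related Fields} 118:147--168, 2000.

\end{thebibliography}

\end{document}
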